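\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\maj}{maj}

\begin{document}

\title{A Major Index for Deletions and Substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define a major index of a word relative to a random reference word, and use it to show that the optimal redundancy of codes of length $n$ correcting one deletion and one substitution is $(2+o(1))\log n$ over every fixed alphabet. The same method gives codes correcting three deletions with redundancy at most $(4+o(1))\log n$.
\end{abstract}

\section{Introduction}

A classical property of the major index is that it records where a letter has been inserted. A \emph{descent} of a permutation $a_1a_2\cdots a_n$ is a position $i$ with $a_i>a_{i+1}$, and the \emph{major index} is the sum of the descents. If a new letter is inserted into a permutation of length $n-1$ at each of the $n$ possible places, the major index goes up by each of $0,1,\dots,n-1$ exactly once; see Gupta \cite{Gupta} and \cite[Lemma 5]{CGYY}. Hence the major index modulo $n$ is enough to undo a deletion. This fact underlies Levenshtein's perfect codes of permutations \cite{Lev92} and Tenengolts' codes of words \cite{Ten}.

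Much less is known when a deletion is accompanied by a second error. The \emph{redundancy} of a code $C$ of length $n$ over $q$ letters is $n\log q-\log|C|$, where logarithms have base $2$. Smagloy, Welter, Wachter-Zeh and Yaakobi \cite{SWWY} studied the least redundancy needed to correct one deletion and one substitution. For binary words they gave a lower bound with leading term $2\log n$ and a construction with leading term $6\log n$. Sun and Ge \cite{SG} lowered the coefficient $6$ to $4$. See also \cite{SCN} for list decoding and \cite{GYM} for a deletion combined with transpositions. For $t$ deletions, Levenshtein \cite{Lev66} placed the coefficient of $\log n$ between $t$ and $2t$, and Alon et al.\ \cite{ABGHK} improved the second-order term. Very recently En Gad \cite{EG} obtained the coefficient $2t-1$ for any $t\ge2$ insertions, deletions and substitutions. His theorem gives $3\log n$ for one deletion and one substitution, and $5\log n$ for three deletions. These are the best bounds we know of in the literature.

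In this paper we close the gap for one deletion and one substitution: the correct coefficient is $2$. We also lower the coefficient for three deletions from $5$ to $4$. Our method has a loose parallel in that of Chen, Gessel, Yan and Yang \cite{CGYY} for set partitions. They first fix a type, namely the sets of minimal and maximal block elements, and then follow a generalized major index through one insertion at a time. The ordinary major index cannot be used for our problem, because a substitution may create or destroy a descent at position $i$, and the resulting change of about $i$ can conceal a deletion. We therefore fix a different kind of type, a noisy copy $z$ of the word, and replace the descents by \emph{cuts} defined in terms of $z$. A bounded number of errors can move the cuts but cannot create or destroy them. Fixing the type costs only $O(\log\log n)$ bits.

Section 2 contains the definitions and the statements of the results. In Section 3 we derive the results from a lemma on reference words, combined with a variant of Behrend's argument \cite{Behrend}. The reference words are constructed in Section 4.

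\section{Definitions and the main results}

Let $\Sigma$ be an alphabet of size $q\ge2$, let $\Sigma^*$ be the set of finite words over $\Sigma$, and let $b\ge1$. Throughout, $q$ and $b$ are fixed, $n$ is sufficiently large, and implied constants may depend on $q$ and $b$. We put $\lambda=\lceil\log n\rceil$ and $[n]=\{1,\dots,n\}$.

A \emph{factor} of a word consists of consecutive letters. A \emph{$b$-edit} changes a word $AuB$ into $AvB$, where $|u|,|v|\le b$. Its \emph{shift} is $|v|-|u|$. For example, a deletion is a $1$-edit of shift $-1$, a substitution is a $1$-edit of shift $0$, and a transposition of adjacent letters is a $2$-edit of shift $0$. A code $C\subseteq\Sigma^n$ \emph{corrects} a class of errors if no word can be obtained from two different members of $C$ by errors of that class.

\begin{thm}\label{mixed}
There is a code $C\subseteq\Sigma^n$ of redundancy at most
\[
2\log n+O\bigl(\sqrt{\log n\log\log n}\bigr)
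\]
that corrects at most one $b$-edit of nonzero shift together with at most one $b$-edit of shift zero, occurring in either order.
\end{thm}

The proof uses the following statistic. Let $z$ be a word, called the \emph{reference}, and let $\ell\ge m\ge L$ be positive integers. Put $N=\lfloor |z|/\ell\rfloor-1$. For $j\in[N]$, the $j$th \emph{zone} of $z$ is the factor
\[
Z_j=z_{j\ell+1}z_{j\ell+2}\cdots z_{j\ell+m}.
\]
A \emph{$j$-match} in a word $y$ is an interval of $L$ positions of $y$ whose letters spell a factor of $Z_j$. The $j$th \emph{cut} $c_j(y)$ is the first position of the leftmost $j$-match. If all the cuts exist and $1<c_1(y)<\cdots<c_N(y)$, we write $y=y^0y^1\cdots y^N$, where $y^j$ begins at $c_j(y)$ for $j\ge1$. The words $y^j$ are the \emph{cells} of $y$. The \emph{major index of $y$ relative to $z$} is
\[
\maj_z(y)=c_1(y)+c_2(y)+\cdots+c_N(y).
\]

\begin{ex}
Let $z=\mathtt{abcdefghijkl}$ and $(\ell,m,L)=(4,3,2)$. The zones are $\mathtt{efg}$ and $\mathtt{ijk}$. The table shows the cells of $z$ and of three words obtained from it by one error.
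\[
\begin{array}{llcc}
\text{error}&\text{cells}&\text{cuts}&\maj_z\\ \hline
\text{none}&\mathtt{abcd|efgh|ijkl}&5,\ 9&14\\
\text{delete }\mathtt b&\mathtt{acd|efgh|ijkl}&4,\ 8&12\\
\text{delete }\mathtt h&\mathtt{abcd|efg|ijkl}&5,\ 8&13\\
\text{replace }\mathtt e\text{ by }\mathtt x&\mathtt{abcdx|fgh|ijkl}&6,\ 9&15
\end{array}
\]
Each of the two deletions lowers $\maj_z$ by the number of cuts to its right. The substitution only moves one cut by a short distance.
\end{ex}

In the rest of the paper we take
\[
\ell=\lambda^5,\qquad m=2\lambda^4,\qquad L=\lambda^3 .
\]
The cuts also give the following bound.

\begin{thm}\label{three}
There is a code $C\subseteq\Sigma^n$ correcting three deletions whose redundancy is at most
\[
4\log n+O\bigl(\sqrt{\log n\log\log n}\bigr).
\]
\end{thm}

The leading term in Theorem \ref{mixed} cannot be improved, and so we obtain the answer to the problem described in the introduction.

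\begin{cor}\label{optimal}
Over every fixed alphabet, the least redundancy of a code of length $n$ correcting one deletion and one substitution is $(2+o(1))\log n$. The same is true for one deletion and one transposition of adjacent letters, and for one burst of at most $b$ deletions and one burst of at most $b$ substitutions.
\end{cor}

\section{Proofs for the main results}

Call two words \emph{close} if one can be changed into the other by at most six $b$-edits. This relation is symmetric. Everything we need about reference words is contained in the following lemma, which is proved in Section 4. Part (b) is our version of the insertion property of the major index.

\begin{lemma}\label{reference}
There are sets $A_z\subseteq\Sigma^n$, indexed by $z\in\Sigma^*$, with the following properties.
\begin{enumerate}
\item[(a)] Let $x\in A_z$. Then $1\le N<n$, and every word $y$ close to $x$ has cuts $1<c_1(y)<\cdots<c_N(y)$ and cells of length at most $3\lambda^5$.
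\item[(b)] Let $y$ and $y'$ both be close to $x\in A_z$, and let $y'$ be obtained from $y$ by one $b$-edit of shift $\delta$. Then there is $k\in[N]$ such that $y$ and $y'$ have the same cells except possibly for those with indices $k-1$ and $k$, and
\[
\bigl|\maj_z(y')-\maj_z(y)-\delta(N-k)\bigr|\le4\lambda^4 .
\]
\item[(c)] Let $G$ be a graph on $\Sigma^n$ in which adjacent words are close. If for every $z$ the subgraph induced on $A_z$ has a proper coloring with $\chi$ colors, then $G$ has an independent set of size at least $q^n/(\chi\lambda^{O(1)})$.
\end{enumerate}
\end{lemma}

Both theorems are proved in two steps. A first check confines the differences between two confusable words to three short stretches. A second check detects all differences of this kind, at the cost of only $(1+o(1))\log n$ bits.

We begin with the second check. The next lemma rests on the convexity argument that Behrend \cite{Behrend} used for three-term progressions. For three single coordinates and a fixed alphabet, the leading coefficient $1$ is the distance-four case of a recent theorem of Yekhanin \cite{Yek}. We need three pairs of adjacent coordinates and a growing alphabet.

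\begin{lemma}\label{pairs}
Let $2\le K\le n$. There are an abelian group $H$ of order at most $n\,2^{O(\sqrt{\log n\log K})}$ and elements $h_1,\dots,h_n\in H$ such that
\[
e_1h_1+\cdots+e_nh_n\ne0
\]
for every nonzero $e\in\mathbb Z^n$ whose entries satisfy $|e_i|<K$ and whose support is contained in the union of three sets of the form $\{i,i+1\}$.
\end{lemma}

\noindent\textbf{Proof.}
Let $d=\lceil\sqrt{\log n/\log K}\,\rceil$ and $s=\lceil n^{1/d}\rceil$. The grid $[s]^d$ has a Hamiltonian path, so we can choose distinct points $\xi_1,\dots,\xi_n\in[s]^d$ with $\|\xi_{i+1}-\xi_i\|=1$, where the norm is Euclidean. Put $\omega_i=1$ for even $i$ and $\omega_i=K$ for odd $i$.

Choose a prime $p$ with $(6K^3)^d<p\le2(6K^3)^d$ and an injection of $(\mathbb Z/6K^3\mathbb Z)^d$ into $\mathbb F_p$. Let $\kappa_i\in\mathbb F_p$ be the image of $\xi_i$ modulo $6K^3$. Define
\[
h_i=\bigl(\omega_i,\ \omega_i\xi_i,\ \omega_i\|\xi_i\|^2,\ 1,\kappa_i,\dots,\kappa_i^5\bigr).
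\]
Here the first component is taken modulo $6K^2$, the $d$ coordinates of the second modulo $6K^2s$, the third modulo $6K^2ds^2$, and the last six in $\mathbb F_p$. Since $s\le2n^{1/d}$, the resulting group has order
\[
K^{O(d)}s^{d+2}\le K^{O(d)}n^{1+2/d}\le n\,2^{O(\sqrt{\log n\log K})}.
\]

Suppose that $e$ is as in the statement and $\sum_ie_ih_i=0$. Put $f_i=e_i\omega_i$. At most six of the $f_i$ are nonzero, and $|f_i|<K^2$. The first three components therefore give equations over the integers:
\begin{equation}\label{moments}
\sum_if_i=0,\qquad\sum_if_i\xi_i=0,\qquad\sum_if_i\|\xi_i\|^2=0 .
\end{equation}
We use the following identity twice. If $\alpha+\beta\ne0$ and $w=(\alpha u+\beta v)/(\alpha+\beta)$, then
\begin{equation}\label{variance}
\alpha\|u\|^2+\beta\|v\|^2=(\alpha+\beta)\|w\|^2+\frac{\alpha\beta}{\alpha+\beta}\,\|u-v\|^2 .
\end{equation}

Split the support of $e$ into nonempty disjoint sets $S_1,\dots,S_r$, with $r\le3$, each consisting of one index or of two consecutive indices. Let
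\[
V_k=\sum_{i\in S_k}f_i,\qquad \eta_k=\frac1{V_k}\sum_{i\in S_k}f_i\xi_i .
\]
By the choice of the $\omega_i$ we have $1\le|V_k|<2K^2$, so $\eta_k$ is defined. Moreover $\|\eta_k-\xi_i\|<K^2$ for $i\in S_k$. By \eqref{variance}, the sum $\sum_{i\in S_k}f_i\|\xi_i\|^2$ differs from $V_k\|\eta_k\|^2$ by at most $K^4$. Thus \eqref{moments} gives
\[
\sum_kV_k=0,\qquad\sum_kV_k\eta_k=0,\qquad\Bigl|\sum_kV_k\|\eta_k\|^2\Bigr|\le3K^4 .
\]
The case $r=1$ is impossible. If $r=2$, then $\eta_1=\eta_2$. If $r=3$, then $V_3=-(V_1+V_2)$ and $\eta_3=(V_1\eta_1+V_2\eta_2)/(V_1+V_2)$, and \eqref{variance} yields
\[
\frac{|V_1V_2|}{|V_3|}\,\|\eta_1-\eta_2\|^2\le3K^4 .
\]
Hence $\|\eta_1-\eta_2\|^2\le6K^6$, and by symmetry the same bound holds for the other two pairs.

In all cases, any two of the points $\xi_i$ with $e_i\ne0$ are at distance at most $\sqrt6K^3+2K^2<6K^3$. Their residues modulo $6K^3$ are therefore distinct, and so are the corresponding $\kappa_i$. The last six components of $\sum_ie_ih_i=0$ now form a Vandermonde system in at most six unknowns. It forces $e_i\equiv0\pmod p$ for all $i$, which contradicts $e\ne0$ and $|e_i|<K<p$. \qed

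\begin{lemma}\label{second}
For every $z$ there is a function $\Phi_z$ on $A_z$, taking at most $n\,2^{O(\sqrt{\log n\log\log n})}$ values, with the following property. Let $x,x'\in A_z$ be distinct and close, and suppose that the indices of the cells in which they differ lie in three intervals, each containing at most $\lambda^5$ integers. Then $\Phi_z(x)\ne\Phi_z(x')$.
\end{lemma}

\noindent\textbf{Proof.}
Group the cells of $x\in A_z$ from left to right into \emph{blocks} $x(1),x(2),\dots$ of $\lambda^5$ cells each, the last block possibly having fewer. There are at most $n$ blocks, each of length at most $3\lambda^{10}$.

Join two words of the same length, at most $3\lambda^{10}$, if deleting at most $18b$ letters from each can make them equal. This graph has maximum degree $\lambda^{O(1)}$. Color it greedily, with separate colors for different lengths. We obtain a coloring $\sigma$ with values in $[K]$, where $K=\lambda^{O(1)}$. With the elements $h_i$ of Lemma \ref{pairs}, put
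\[
\Phi_z(x)=\sum_i\sigma(x(i))\,h_i .
\]

Let $x,x'$ be as in the statement, and let $e_i=\sigma(x(i))-\sigma(x'(i))$. Each of the three intervals meets at most two consecutive blocks. By Lemma \ref{pairs}, it remains only to show that $e\ne0$.

Suppose $e=0$. Then $x(i)$ and $x'(i)$ have the same length for every $i$, so they occupy the same positions in $x$ and $x'$. Since $x$ and $x'$ are close, they have a common subsequence that omits at most $6b$ letters from each. The two positions of any letter of this subsequence differ by at most $6b$. Thus all but at most $18b$ letters of $x(i)$ are matched to letters of $x'(i)$. As $\sigma$ is a proper coloring, $x(i)=x'(i)$ for every $i$. This contradicts $x\ne x'$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{mixed}.}
Join two distinct words of $\Sigma^n$ if the permitted errors can change them into the same word. The codes in question are the independent sets of this graph $G$. Color $x\in A_z$ with the pair
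\[
\bigl(\maj_z(x)\bmod 2bn,\ \Phi_z(x)\bigr).
\]
At most $n^2\,2^{O(\sqrt{\log n\log\log n})}$ colors are used. By Lemma \ref{reference}(c), it suffices to show that the coloring is proper.

Let $x,x'\in A_z$ be adjacent, with $\maj_z(x)\equiv\maj_z(x')\pmod{2bn}$. Follow the errors from $x$ to the common word, and then reverse the errors of $x'$. This changes $x$ into $x'$ by at most four $b$-edits, and every intermediate word is close to $x$. So Lemma \ref{reference}(b) assigns an index $k$ to each edit. Since $|x|=|x'|$, there are two cases.

In the first case there are at most two edits, both of shift zero. Then the cells in which $x$ and $x'$ differ have indices in two intervals of two integers each.

In the second case there are one edit of shift $\delta\ne0$, one of shift $-\delta$, and at most two of shift zero. Let $k$ and $k'$ be the indices of the first two. Summing the estimate of Lemma \ref{reference}(b) over all the edits, we get
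\[
\bigl|\maj_z(x')-\maj_z(x)-\delta(k'-k)\bigr|\le16\lambda^4 .
\]
In particular $|\maj_z(x')-\maj_z(x)|\le bn+16\lambda^4<2bn$, so the two major indices are equal. It follows that $|k-k'|\le16\lambda^4$. The cells changed by these two edits thus have indices in a single interval of at most $16\lambda^4+2\le\lambda^5$ integers. Each edit of shift zero requires one more interval.

In both cases Lemma \ref{second} gives $\Phi_z(x)\ne\Phi_z(x')$. \qed

\medskip

\noindent\textbf{Proof of Corollary \ref{optimal}.}
The upper bounds are special cases of Theorem \ref{mixed}. The lower bound is a standard packing argument (compare \cite{SWWY}), which we include for completeness.

Write $x=uv$ with $|u|=\lfloor n/2\rfloor$. Call $x$ \emph{typical} if each of $u$ and $v$ has at least $n/8$ pairs of adjacent unequal letters. In a uniformly random word, adjacent pairs are unequal independently, each with probability at least $1/2$. So all but $q^ne^{-\Omega(n)}$ words are typical.

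If $x$ is typical, one deletion in $u$ gives at least $n/8$ different words, one for each run of equal letters. One substitution in $v$ gives at least $n/8$ different words, and so does one adjacent transposition in $v$. Hence $x$ gives at least $n^2/64$ words of length $n-1$. These sets are disjoint for different codewords, so
\[
|C|\le64q^{n-1}/n^2+q^ne^{-\Omega(n)}.
\]
The redundancy is therefore at least $2\log n-O(1)$. The bound for bursts follows, since a single error is a burst. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{three}.}
Take $b=1$, and join two distinct words of $\Sigma^n$ if they have a common subsequence of length $n-3$. For a word $y$ with cells $y^0,\dots,y^N$, let
\[
\varepsilon(y)=\bigl(|y^0|,\dots,|y^N|\bigr)\bmod2 .
\]
The binary BCH code of length $2^r-1$ and designed distance $7$ has at most $3r$ parity checks \cite{MS}. Taking $r=\lambda+1$, we obtain a linear map $\Psi$ on $\mathbb F_2^{N+1}$ that has $O(n^3)$ values and is nonzero on every nonzero vector of weight at most six. Color $x\in A_z$ with
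\[
\bigl(\Psi(\varepsilon(x)),\ \Phi_z(x)\bigr).
\]
At most $n^4\,2^{O(\sqrt{\log n\log\log n})}$ colors are used, and again we need only show that the coloring is proper.

Let $x,x'\in A_z$ be adjacent, with $\Psi(\varepsilon(x))=\Psi(\varepsilon(x'))$. We can change $x$ into $x'$ by three deletions and three insertions. By Lemma \ref{reference}(b), each of these edits changes at most two adjacent cells, and it changes their total length by one. So it flips exactly one coordinate $i$ of $\varepsilon$, and the cells it changes have indices in $\{i-1,i,i+1\}$.

Thus $\varepsilon(x)-\varepsilon(x')$ has weight at most six, and it must be zero. Every coordinate is then flipped an even number of times, so at most three different coordinates are flipped. The cells in which $x$ and $x'$ differ therefore have indices in three intervals of three integers each. Lemma \ref{second} gives $\Phi_z(x)\ne\Phi_z(x')$. \qed

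\begin{remark}
En Gad \cite{EG} leaves open whether his coefficient $2t-1$ is optimal. Theorem \ref{three} shows that it is not optimal for three deletions. However, it does not determine the true coefficient in that case, for which the known lower bound is $3$. Both of our theorems are existence results, and we make no claim about efficient encoding or decoding.
\end{remark}

\section{The random reference word}

In this section we prove Lemma \ref{reference}. The reference will be a noisy copy of $x$. The noise must be strong enough to mask a few edits, and weak enough to leave the zones recognizable.

Let $\rho=\lambda^{-7}$, and define a probability distribution on $\Sigma^*$ by
\[
\pi(w)=\frac{c}{(2q)^{|w|}(|w|+1)^2},
\]
where $c\le1$ is the normalizing constant. Given a word $x$, declare each of its positions \emph{noisy} with probability $\rho$, independently. Replace the letter in each noisy position by an independent, possibly empty, word with distribution $\pi$, and keep the other letters. Let $\mu_x(z)$ be the probability that the result is $z$.

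\begin{lemma}\label{ratio}
There is $\Lambda=\lambda^{O(1)}$ such that $\mu_x(z)\le\Lambda\mu_{x'}(z)$ for all close words $x,x'\in\Sigma^n$ and all $z$.
\end{lemma}

\noindent\textbf{Proof.}
Write $*$ for convolution with respect to concatenation, so that $\mu_{uv}=\mu_u*\mu_v$. For a single letter $a$ we have $\rho\pi\le\mu_a\le C_1\pi$ pointwise, with a constant $C_1$. Since
\[
\sum_{i=0}^k\frac1{(i+1)^2(k-i+1)^2}=O\Bigl(\frac1{(k+1)^2}\Bigr),
\]
we also have $\pi*\pi\le C_2\pi$ for a constant $C_2$. Hence, for letters $a$ and $a'$,
\[
c\rho\,\mu_a\ \le\ \mu_a*\mu_{a'}\ \le\ C_1^2C_2\,\pi\ \le\ C_1^2C_2\rho^{-1}\mu_a .
\]
The first inequality holds because $a'$ is replaced by the empty word with probability $c\rho$. The same bounds hold for $\mu_{a'}*\mu_a$.

Convolution preserves pointwise inequalities. So deleting one letter from a word of length at least two changes every $\mu_x(z)$ by a factor of at most $O(1/\rho)$ in either direction. Close words are related by at most $12b$ deletions and insertions, and the lemma follows. \qed

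\medskip

Call a word $x\in\Sigma^n$, together with an outcome of the noise, \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(G1)] No word of length $3\lambda$ occurs as a factor of $x$ at two different positions.
\item[(G2)] Every replacement word has length at most $2\lambda$.
\item[(G3)] Among any $\lambda^6$ consecutive positions of $x$, at most $\lambda$ are noisy.
\end{enumerate}
Conditions like (G1) are also used in \cite{ABGHK,EG}. Let $A_z$ be the set of words $x\in\Sigma^n$ that yield $z$ in some good outcome.

If $x$ is uniformly random, the three conditions fail with probabilities at most $n^2q^{-3\lambda}$, $n2^{-2\lambda}$ and $n(\lambda^6\rho)^{\lambda}$, respectively. All three tend to zero. Therefore
\begin{equation}\label{mass}
\sum_z\sum_{x\in A_z}\mu_x(z)\ge q^n/2 .
\end{equation}

\medskip

\noindent\textbf{Proof of Lemma \ref{reference}(a).}
Fix a good outcome in which $x$ yields $z$. By (G2) and (G3) we have $n/2\le|z|\le2n$, so $1\le N<n$.

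The \emph{origin} of a letter of $z$ is the position of $x$ that produced it. The letter is \emph{clean} if this position is not noisy. A \emph{strand} is a maximal sequence of consecutive clean letters with consecutive origins.

Consider a factor $F$ of $z$ with $|F|\le2\lambda^5$. Let $I$ be the interval from the origin of its first letter to the origin of its last letter. Every position of $I$ that is not noisy contributes one letter to $F$. By (G3), this forces $|I|<\lambda^6$, and so $I$ has at most $\lambda$ noisy positions. Together with (G2), this gives:
\begin{quote}
$(*)$ At most $2\lambda^2$ letters of $F$ are not clean, the clean letters of $F$ lie in at most $\lambda+1$ strands, and $|I|$ differs from $|F|$ by at most $2\lambda^2$.
\end{quote}

Let $o_j$ be the origin of the first letter of $Z_j$. By (G3), the first letter of $z$ has origin at most $\lambda+1$, and the last has origin at least $n-\lambda$. Applying $(*)$ to the factors of $z$ between the beginnings of the zones, and to the factors at its two ends, we find
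\begin{equation}\label{spacing}
o_1=\lambda^5+O(\lambda^2),\qquad o_{j+1}-o_j=\lambda^5+O(\lambda^2),\qquad n-o_N\le2\lambda^5+O(\lambda^2).
\end{equation}

Now let $y$ be obtained from $x$ by at most six $b$-edits. Call a letter of $y$ \emph{clean} if it is a letter of $x$ that no edit has replaced, and define its origin and the strands of $y$ as above. At most $6b$ letters of $y$ are not clean, and at most $6b$ letters of $x$ are lost. There are at most seven strands, and the position of a clean letter differs from its origin by at most $6b$. We claim:
\begin{quote}
$(**)$ For every $j\in[N]$, the word $y$ has a $j$-match, and all its $j$-matches are contained in the interval $R_j=[\,o_j-\lambda^4,\ o_j+3\lambda^4\,]$.
\end{quote}

At least $2\lambda^4-2\lambda^2-6b$ positions of $x$ are origins of clean letters in both $Z_j$ and $y$. The strands of $z$ and of $y$ divide these positions into at most $\lambda+7$ intervals. One of the intervals has at least $\lambda^3$ elements, and it provides a $j$-match.

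Next take any $j$-match in $y$, and place it alongside an equal factor of $Z_j$. At no fewer than $\lambda^3-2\lambda^2-6b$ offsets, both letters are clean. These offsets form at most $\lambda+7$ intervals, on each of which the origins are consecutive in both words. One of the intervals has at least $3\lambda$ elements. It gives two equal factors of $x$, which have the same position by (G1).

So the match contains a clean letter whose origin is also the origin of a letter of $Z_j$. By $(*)$, this origin lies between $o_j$ and $o_j+2\lambda^4+2\lambda^2$. Every position of the match is within $\lambda^3+6b$ of it, and this proves $(**)$.

In particular $c_j(y)\in R_j$. By \eqref{spacing}, the cuts are increasing, $c_1(y)>1$, and every cell has length at most $3\lambda^5$. \qed

\medskip

\noindent\textbf{Proof of Lemma \ref{reference}(b).}
Write $y=AuB$ and $y'=AvB$, where $|u|,|v|\le b$ and $\delta=|v|-|u|$. Choose $k\in[N]$ so that $o_k$ is as near as possible to $|A|$. By \eqref{spacing}, we have $o_j\le|A|-\lambda^5/4$ for $j<k$ and $o_j\ge|A|+\lambda^5/4$ for $j>k$. Statement $(**)$ applies to both $y$ and $y'$.

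For $j<k$, all $j$-matches of both words lie within $A$, so $c_j(y')=c_j(y)$. For $j>k$, all $j$-matches of both words lie within $B$, so $c_j(y')=c_j(y)+\delta$. Finally, $c_k(y)$ and $c_k(y')$ both belong to $R_k$, so they differ by at most $4\lambda^4$. Summing over $j$ gives the estimate for $\maj_z$.

The cells with indices less than $k-1$ lie within $A$, and those with indices greater than $k$ lie within $B$. Hence these cells are unchanged. \qed

\medskip

It remains to combine the colorings of the different sets $A_z$. We use correlated sampling, a device that goes back to Broder \cite{Broder} and to Kleinberg and Tardos \cite{KT}. The way we use it is similar to the random partitions of Calinescu, Karloff and Rabani \cite{CKR}.

\medskip

\noindent\textbf{Proof of Lemma \ref{reference}(c).}
For each $z$, let $I_z\subseteq A_z$ be a color class for which $\sum_{x\in I_z}\mu_x(z)$ is largest. Each $I_z$ is independent in $G$, and by \eqref{mass},
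\[
\sum_z\sum_{x\in I_z}\mu_x(z)\ge\frac{q^n}{2\chi}.
\]

Give $\Sigma^*\times\mathbb R$ the product of counting measure and Lebesgue measure. With $\Lambda\ge1$ as in Lemma \ref{ratio}, put
\[
\Omega_x=\{(z,u):0<u\le\Lambda\mu_x(z)\}\qquad(x\in\Sigma^n).
\]
Each $\Omega_x$ has measure $\Lambda$. Draw an infinite sequence of independent uniform points from the union of the $\Omega_x$. Let $(z_x,u_x)$ be the first point of the sequence that lies in $\Omega_x$. It exists almost surely and is uniformly distributed in $\Omega_x$. Define
\[
C=\{\,x\in\Sigma^n: u_x\le\mu_x(z_x)\text{ and }x\in I_{z_x}\}.
\]
The expected size of $C$ is
\[
\frac1\Lambda\sum_z\sum_{x\in I_z}\mu_x(z)\ge\frac{q^n}{2\chi\Lambda}.
\]

Suppose that $x,x'\in C$ are adjacent. By Lemma \ref{ratio},
\[
u_x\le\mu_x(z_x)\le\Lambda\mu_{x'}(z_x),
\]
so $(z_x,u_x)$ lies in $\Omega_{x'}$. In the same way $(z_{x'},u_{x'})$ lies in $\Omega_x$. Each of the two points therefore comes no later than the other in the sequence, and they coincide. But then $x$ and $x'$ belong to the same independent set $I_z$, a contradiction.

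Thus $C$ is always independent, and in some outcome it has at least $q^n/(2\chi\Lambda)$ elements. \qed

\medskip

We end by comparing $\maj_z$ with the classical statistic. The proof of \cite[Lemma 5]{CGYY} distinguishes two kinds of insertion. If the insertion creates no descent, the major index increases by the number of descents to its right. If it creates a descent, the major index increases in addition by a term equal to the position, up to a bounded amount.

Lemma \ref{reference}(b) is the first of these rules, with cuts in place of descents and with an error of at most $4\lambda^4$. The second rule has no counterpart, since $z$ fixes the number of cuts, just as the type of a set partition in \cite{CGYY} fixes the number of arcs. This is why an edit of shift zero changes $\maj_z$ so little, and why $\maj_z$ still locates a deletion when a substitution is present.

\end{document}
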